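\documentclass{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\CC}{\mathbb C}
\newcommand{\chat}{\widehat{\mathbb C}}
\newcommand{\Hs}{\mathbb H^3}
\newcommand{\T}{\mathcal T}
\newcommand{\g}{\mathfrak g}
\newcommand{\del}{\partial}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Jac}{\operatorname{Jac}}
\newcommand{\Ep}{\operatorname{Ep}}
\newcommand{\hol}{\operatorname{hol}}
\newcommand{\res}{\operatorname{res}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\def\eproof{$\Box$\medskip}

\begin{document}

\title{Volume rigidity for projective structures and applications to hyperbolic 3-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Consider the representations of a 3-manifold group that restrict to the holonomy of a projective structure on a given conformal boundary. We show that the convex cocompact one has strictly the largest renormalized volume, and that the loss of volume bounds the $L^1$-distance between the Schwarzians, with a universal constant. We deduce a uniformization theorem for every Lagrangian component of the character variety, and a bound on the change in the projective boundary under any degree one map or the drilling of any link.
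\end{abstract}

\section{Introduction}
Let $N$ be a compact, connected, oriented, hyperbolizable 3-manifold whose boundary $S$ is non-empty and has all components of genus at least two. By the Ahlfors--Bers theorem, each $X$ in the Teichm\"uller space $\T(S)$ is the conformal boundary of a convex cocompact structure $M_X$ on $N$. This gives a projective structure $\Sigma_X$ on $X$. We write $\Phi_\Sigma$ for the Schwarzian of a projective structure $\Sigma$, abbreviate $\Phi_{\Sigma_X}$ to $\Phi_X$, and put $\|\Phi\|_1=\int_X|\Phi|$.

In general $X$ has other projective structures whose holonomy extends over $N$. Let $G=\mathsf{PSL}_2(\CC)$. An {\em extension} of $\Sigma$ is a representation $\rho\colon\pi_1(N)\to G$ whose restriction to each component of $S$ is conjugate to the holonomy of $\Sigma$. It need not be discrete or faithful. The usual definition of renormalized volume makes sense for such a pair (see Section \ref{variation}) and gives a number $V_R(\rho,\Sigma)$. For $\Sigma$ a structure on $X$ we study the {\em deficit}
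$$h(\rho,\Sigma)=V_R(M_X)-V_R(\rho,\Sigma).$$

We first record its derivative. For convex cocompact representations this is the variational formula of Takhtajan--Teo \cite{TT} and Krasnov--Schlenker \cite{KS}.

\begin{theorem}\label{derivative}
Let $(\rho_\tau,\Sigma_\tau)$ be a smooth path of projective structures with extensions. If the underlying path in $\T(S)$ has tangent vector $\mu$ at $X$, then
$$\dot h=\Re\int_X(\Phi_X-\Phi_\Sigma)\,\mu.$$
\end{theorem}

Our main result compares $h$ with the Schwarzians themselves.

\begin{theorem}\label{main}
There is a universal constant $C_0$ such that for every $N$, every projective structure $\Sigma$ on $X\in\T(S)$ and every extension $\rho$ of $\Sigma$,
$$\|\Phi_\Sigma-\Phi_X\|_1\le C_0\big(V_R(M_X)-V_R(\rho,\Sigma)\big).$$
In particular $V_R(\rho,\Sigma)\le V_R(M_X)$. The volumes are equal only if $\Sigma=\Sigma_X$ and $\rho$ is conjugate to the holonomy of $M_X$.
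\end{theorem}

The last two assertions are an infinite volume version of the volume rigidity theorem of Gromov, Thurston and Goldman (see \cite{Th,Dun,FK}). When $N$ is a product they characterize Bers' simultaneous uniformization: among pairs of oppositely oriented projective structures on $X$ and $Y$ with a common holonomy, the quasi-Fuchsian pair is the unique one of maximal volume. The proof uses the barycenter map of Douady--Earle \cite{DE} and Besson--Courtois--Gallot \cite{BCG}. For a use of this map with convex cores see Storm \cite{St}. A complementary comparison for renormalized volume, in which the metric varies and not the representation, is given in \cite{scal}.

Together, the two theorems say that $|dh|\le C_0h$ in the Teichm\"uller metric and that $h$ controls $\Sigma$. This stops $\Sigma$ from escaping to infinity as $X$ moves. To state the consequence, let $P(S)$ be the space of marked projective structures, with projection $\pi\colon P(S)\to\T(S)$ and holonomy map $\hol$ to the character variety of $S$. Given an irreducible subvariety $R\subset\Hom(\pi_1(N),G)$, let $E$ be the Zariski closure of its image in this character variety and let $P_E=\hol^{-1}(E)$. We say $R$ is {\em full} if $\dim E=\dim\T(S)$. By Poincar\'e duality, every generically reduced component whose generic member is irreducible on each component of $S$ is full.

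\begin{theorem}\label{uniformize}
The map $\pi\colon P_E\to\T(S)$ has discrete fibers. If $R$ is full then:
\begin{enumerate}
\item $\pi$ is locally a finite branched covering, and every $C^1$ path in $\T(S)$ has a lift starting at any given point of $P_E$ over its initial point. In particular each component of $P_E$ maps onto $\T(S)$.
\item Whenever $\rho\in R$ is an extension of a projective structure $\Sigma$ on $X$,
$$\|\Phi_\Sigma-\Phi_X\|_1\le 2\big(V_R(M_X)-V_R(\rho,\Sigma)\big).$$
\end{enumerate}
\end{theorem}

Discreteness of the fibers is a theorem of Dumas \cite{Dum}, who used it to show that skinning maps are finite-to-one. We obtain a different proof. When $N$ is a product, (1) is due to Baba \cite{Baba}. For other manifolds it extends the existence half of the Ahlfors--Bers theorem to all full components. Indeed, suppose some $\rho$ in a full $R$ is non-elementary and lifts to $\mathsf{SL}_2(\CC)$ on each component of $S$. Then $P_E$ is non-empty by Gallo--Kapovich--Marden \cite{GKM}, so {\em every} $X\in\T(S)$ carries a projective structure with holonomy in $E$.

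The constant $2$ is attained in the simplest example. Take the solid torus with holonomy $z\mapsto e^\ell z$, use the flat metric on its boundary, and let $\Sigma$ have developing map $z^n$. The Epstein surfaces are tubes, the two renormalized volumes are $-\pi\ell/2$ and $-\pi n^2\ell/2$, and the Schwarzian $\frac{1-n^2}{2z^2}dz^2$ has norm $\pi(n^2-1)\ell$. We do not know if the constant $2$ works when $R$ is not full.

\subsubsection*{Application to degree one maps and drilling}
In \cite{BB1,BB2} Bridgeman and Bromberg seek bounds, independent of the topology, on the change in the projective boundary when geodesics are drilled out of a convex cocompact manifold. They follow a path of cone-manifolds, so the geodesics must be short. Theorem \ref{main} gives such a bound in terms of volume. It needs no such path and no hypothesis on the curves. Write $\Phi_M$ for the Schwarzian of the projective boundary of $M$.

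\begin{theorem}\label{maps}
Let $M$ and $M'$ be convex cocompact, with conformal boundaries $X$ and $X'$ as above, and let $\psi\colon(M\cup X,X)\to(M'\cup X',X')$ be a map of degree $d$ that restricts to a holomorphic covering $X\to X'$.
\begin{enumerate}
\item We have $\|\Phi_M-\psi^*\Phi_{M'}\|_1\le C_0\big(V_R(M)-d\,V_R(M')\big)$. The right side vanishes only if $\psi$ is homotopic to a locally isometric covering.
\item If $d=1$, then $C_0$ can be replaced by $2$.
\item Let $K\subset M$ be any link with hyperbolizable complement, and let $\hat M$ be the geometrically finite structure on $M-K$ with conformal boundary $X$. Then
$$\|\Phi_{\hat M}-\Phi_M\|_1\le 2\big(V_R(\hat M)-V_R(M)\big).$$
\end{enumerate}
\end{theorem}

When the boundary is incompressible, Nehari's bound $\|\Phi\|_\infty\le 3/2$ turns (3) into $\|\Phi_{\hat M}-\Phi_M\|_2^2\le 6(V_R(\hat M)-V_R(M))$. This has the form of the $L^2$-bound of \cite{BB1}, with the gain in volume in place of the length.

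\section{Variation of volume}\label{variation}
\subsubsection*{Preliminaries}
Write $M=M_X=\Hs/\Gamma$ and $X=\Omega/\Gamma$. The limit set $\chat-\Omega$ has area zero. A projective structure $\Sigma$ on $X$ with an extension $\rho$ is the same as a locally univalent, $\rho$-equivariant holomorphic map $f\colon\Omega\to\chat$. By the chain rule for the Schwarzian, $Sf=\Phi_\Sigma-\Phi_X$. Let $k_z\in G$ be the M\"obius transformation with the same 2-jet as $f$ at $z$. Then $k_{\gamma z}=\rho(\gamma)k_z\gamma^{-1}$.

We use the following facts about Epstein surfaces \cite{Ep,KS}. The hyperbolic metric $g_X$ determines for each $z\in\Omega$ a unit speed geodesic $r\mapsto\Ep^\Sigma_r(z)$ ending at $f(z)$. The visual metric from $\Ep^\Sigma_r(z)$, pulled back by $f$, agrees to first order at $z$ with $e^{2r}g_X$. For large $r$ the map $\Ep^\Sigma_r$ is an immersion normal to these geodesics. Its metric and shape operator are
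$$\tfrac14(e^r+e^{-r}\hat B)^*g_X\qquad\mbox{and}\qquad(e^r+e^{-r}\hat B)^{-1}(e^r-e^{-r}\hat B),$$
where $\hat B$ has eigenvalues $1\pm2\|\Phi_\Sigma(z)\|$. So its area form $dA_r$ and mean curvature $H$ satisfy
\begin{equation}\label{area}
dA_r=\tfrac14(e^{2r}+2+e^{-2r}\det\hat B)\,dA_X,\qquad H\,dA_r=\tfrac14(e^{2r}-e^{-2r}\det\hat B)\,dA_X.
\end{equation}
Write $\Ep_r$ for the Epstein map of $\Sigma_X$. The description by jets gives $\Ep^\Sigma_r(z)=k_z(\Ep_r(z))$.

For large $r$ the surfaces $\Ep_r$ foliate the ends of $M$ and bound compact submanifolds $M_r$. If $x=\Ep_r(z)$ we write $k_x=k_z$ and $t=e^{-r}$. As $\Hs$ is contractible, there is a smooth $\rho$-equivariant map $D\colon\Hs\to\Hs$ with $D(x)=k_x(x)$ outside a compact subset of $M$. For large $r$ define
$$V_R(\rho,\Sigma)=\int_{M_r}D^*\vol-\frac12\int_XH\,dA_r-\pi|\chi(S)|\,r.$$
This is independent of $D$ by Stokes' theorem, and of $r$ by \eqref{area}. When $f$ is the identity it is $V_R(M)$. Since $D$ can locally be chosen to vary continuously, in the $C^1$ topology, with $(\rho,\Sigma)$, the function $h$ is continuous. By \eqref{area},
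\begin{equation}\label{deficit}
h(\rho,\Sigma)=\int_{M_r}(1-\Jac D)+O(e^{-2r}),
\end{equation}
and in a smooth family the derivative of the error is also $O(e^{-2r})$.

We identify the Lie algebra $\g$ of $G$ with the holomorphic vector fields on $\chat$, and also with the Killing fields on $\Hs$. Let $\kappa$ be the complex bilinear form whose value on $(\alpha w^2+\beta w+\gamma)\del_w$ is the discriminant $\beta^2-4\alpha\gamma$. Then $\kappa((w-z)^2\del_w,Y)=-2Y(z)$. With the standard orientation of upper half space, at every point of $\Hs$ we have
\begin{equation}\label{killing}
\iota_Y\vol=\tfrac12\,d(iY)^\flat,\qquad\Im\kappa(Y,Z)=-\langle Y,iZ\rangle-\langle iY,Z\rangle.
\end{equation}
To check these, split each field into a translation and a rotation at the point. With this orientation, the boundary orientation of $\del M_r$ is opposite to the complex orientation of $X$.

Differentiating the 2-jet of $f$ gives
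$$a_0:=k^{-1}dk=\tfrac12Sf(z)\,(w-z)^2\del_w\otimes dz.$$
This is a $\Gamma$-equivariant $\g$-valued 1-form on $\Omega$. We pull it back to the ends of $M$.

\begin{lemma}\label{pairing}
Let $c\colon\Gamma\to\g$ be a cocycle. Let $v$ be a smooth vector field on $\Omega$ with $v-\gamma_*v=c(\gamma)$ and put $\mu=\bar\del v$. If $\sigma\colon\Omega\to\g$ is smooth and $\sigma(\gamma z)=\gamma_*\sigma(z)+c(\gamma)$, then
$$\int_X\kappa(a_0\wedge d\sigma)=2i\int_XSf\,\mu.$$
\end{lemma}

{\bf Proof:} Let $y(z)$ be the value of the vector field $\sigma(z)$ at $z$. Then $\kappa(a_0\wedge d\sigma)=-Sf\,dz\wedge dy=2i\,Sf\,\bar\del y$, where the last expression is read as a density on $X$. The vector field $y-v$ is $\Gamma$-invariant and $Sf$ is holomorphic, so $\int_XSf\,\bar\del(y-v)=0$. \eproof

\subsubsection*{The first variation}
We need a form of the Schl\"afli formula for equivariant maps. Let $D_\tau\colon\tilde N\to\Hs$ be a smooth family of $\rho_\tau$-equivariant maps. Choose a smooth $\sigma\colon\tilde N\to\g$ such that $\sigma(x)$ has value $\dot D(x)$ at $D(x)$ and
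$$\sigma(\gamma x)=\rho(\gamma)_*\sigma(x)+\dot\rho(\gamma)\rho(\gamma)^{-1}.$$
These conditions are affine, so $\sigma$ exists and any choice on the boundary extends. Below, $\g$-valued forms are evaluated as Killing fields at $D(x)$.

\begin{lemma}\label{schlafli}
$\displaystyle\frac{d}{d\tau}\int_ND_\tau^*\vol=-\frac12\int_{\del N}\langle i\,d\sigma\wedge dD\rangle.$
\end{lemma}

{\bf Proof:} The derivative of $D_\tau^*\vol$ is $d(D^*\iota_{\dot D}\vol)$. By \eqref{killing},
$$d\langle i\sigma,dD\rangle=\langle i\,d\sigma\wedge dD\rangle+2D^*\iota_{\dot D}\vol.$$
So the derivative is $-\frac12d\langle i\,d\sigma\wedge dD\rangle$. This primitive descends to $N$ and we apply Stokes' theorem. \eproof

{\bf Proof of Theorem \ref{derivative}:} Identify the conformal boundaries by a smooth family of diffeomorphisms. Let $v$ be the velocity of the lifted family $\Omega\to\Omega_\tau$, so that $\mu=\bar\del v$ represents the tangent vector. Fix a large $r$. Choose smooth families of equivariant maps $D^1,D^2\colon\tilde N\to\Hs$ that restrict to $\Ep_r$ and $\Ep_r^\Sigma$ on the boundary, and let $V_1,V_2$ be their volumes. By \eqref{deficit}, $\dot h=\dot V_1-\dot V_2+O(e^{-2r})$.

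At a boundary point $z$ choose $\sigma(z)$ to be tangent to the motion of the whole parameterized geodesic $s\mapsto\Ep_s(z)$. This choice is independent of $r$. Put $\omega=d\sigma$. On the boundary $D^2=kD^1$, so for $D^2$ we may use $k_*\sigma+\dot kk^{-1}$.

We compare the two integrands of Lemma \ref{schlafli} at a point $z_0$. They are unchanged if the two families are moved by isometries depending only on $\tau$. So we may assume that $\sigma(z_0)=0$ and that $k_{z_0}$ is the identity for all $\tau$. At $z_0$ we then have
$$dD^2=dD^1+a_0,\qquad d(k_*\sigma+\dot kk^{-1})=\omega+\dot a_0,\qquad d\dot D^1=\omega.$$
The second integrand minus the first is therefore
\begin{equation}\label{three}
\langle i\omega\wedge a_0\rangle+\langle i\dot a_0\wedge dD^1\rangle+\langle i\dot a_0\wedge a_0\rangle.
\end{equation}
The values of $a_0$ and $\dot a_0$ are vector fields vanishing to second order at $z_0$. These have length $O(e^{-r})$ at $\Ep_r(z_0)$, so the last term is $O(e^{-2r})$.

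For the middle term, trivialize the normal bundle of the geodesic by parallel transport. Then $dD^1=e^rJ_++e^{-r}J_-$ with $J_+$ complex linear in $dz$, while $ia_0=e^{-r}A$ with $A$ conjugate linear in $dz$. Hence $\langle A\wedge J_+\rangle=0$, and $\langle ia_0\wedge dD^1\rangle$ is $e^{-2r}$ times a form independent of $r$. This holds for every $\tau$. Differentiating in $\tau$ gives
$$\langle i\dot a_0\wedge dD^1\rangle=-\langle ia_0\wedge\omega\rangle+O(e^{-2r}).$$
By \eqref{killing}, the expression \eqref{three} equals $\Im\kappa(a_0\wedge\omega)+O(e^{-2r})$, uniformly in $z_0$. Taking account of the orientation of the boundary, Lemmas \ref{schlafli} and \ref{pairing} give
$$\dot V_2-\dot V_1=\Re\int_XSf\,\mu+O(e^{-2r}).$$
Let $r\to\infty$. \eproof

\section{Volume bounds on locally univalent maps}
We now prove Theorem \ref{main}. For $p\in\Hs$ let $\nu_p$ be the visual probability measure on $\chat$. Let $u_p(\xi)\in T_p\Hs$ be the unit vector pointing to $\xi$. For $m\in G$ define
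$$\beta(p,m)^2=\int\big|u_p(m^{-1}f(\xi))-u_p(\xi)\big|^2d\nu_p(\xi),\qquad\beta(p)=\inf_{m\in G}\beta(p,m).$$
The function $\beta$ descends to $M$ and measures how far $f$ is from a M\"obius transformation as seen from $p$. It is modeled on the coefficients used by Dorronsoro \cite{Dor} for affine approximation. The proof has three steps:
\begin{itemize}
\item The barycenter extension $F$ of $f$ satisfies $\beta^2\le41(1-\Jac F)$.
\item Near infinity $F$ is so close to $D$ that $h=\int_M(1-\Jac F)$.
\item From the best M\"obius approximations we build a 1-form whose exterior derivative is $O(\beta^2)$ and whose boundary value is $a_0$. Stokes' theorem then bounds $\|Sf\|_1$ by $\int_M\beta^2$.
\end{itemize}

\subsection{The barycenter map}
Since $f$ has countable fibers, the probability measure $f_*\nu_p$ has no atoms. Its barycenter $F(p)$ is the unique point $y$ with $\int u_y(f(\xi))\,d\nu_p(\xi)=0$. Equivalently, it is the minimum of the $f_*\nu_p$-average of the Busemann functions \cite{DE,BCG}. The map $F$ is $\rho$-equivariant.

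Fix $p$ and write $u=u_p(\xi)$ and $u'=u_{F(p)}(f(\xi))$. Define linear maps
$$T=\int u'\otimes u'\,d\nu_p,\qquad K=\int u'\otimes u\,d\nu_p.$$
The Hessian of the averaged Busemann function is $I-T$, which is positive definite, and the derivative of $\nu_p$ is $2\langle u,\cdot\rangle\nu_p$. So $F$ is smooth and
\begin{equation}\label{dF}
dF=2(I-T)^{-1}K.
\end{equation}
The inequality $\Jac F\le1$ is due to Besson, Courtois and Gallot. We need a quantitative version.

\begin{lemma}\label{jacobian}
$\beta(p)^2\le41\,(1-\Jac F(p))$.
\end{lemma}

{\bf Proof:} Put $\eta=1-\Jac F(p)$. As $\beta\le2$ we may assume $\Jac F(p)>0$. The coordinates of $\sqrt3\,u$ are orthonormal in $L^2(\nu_p)$, so Bessel's inequality gives $3KK^*\le T$. Thus $T$ is invertible, the singular values of $A=\sqrt3\,T^{-1/2}K$ are at most $1$, and
$$\Jac F(p)=J\det A,\qquad J=\frac{8\sqrt{\det T}}{3^{3/2}\det(I-T)}.$$

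Let $\lambda_i$ be the eigenvalues of $T$. They sum to $1$. Let $e_2,e_3$ be their elementary symmetric functions, and put $x=\sum(\lambda_i-\frac13)^2\le\frac23$. We have $\det(I-T)=e_2-e_3$ and $3e_3\le e_2^2$, so $J\le 8e_2/(9(e_2-e_3))$. Also
$$\frac{e_2}{e_3}=9+\sum_{i<j}\frac{(\lambda_i-\lambda_j)^2}{\lambda_i\lambda_j}\ge9+12x.$$
Therefore
$$1-J\ge\frac19\left(1-\frac{9e_3}{e_2}\right)\ge\frac19\cdot\frac{12x}{17}\ge\frac x{13}.$$
It follows that $0\le x\le13\eta$ and $\det A\ge1-\eta$. So in the polar decomposition $A=PU$ we have $P\ge(1-\eta)I$, and $U$ is an orientation preserving isometry. Now
$$\sum\sqrt{\lambda_i/3}=1-\tfrac12\sum\big(\sqrt{\lambda_i}-\sqrt{1/3}\big)^2\ge1-\tfrac32x,$$
and hence
$$\int|u'-Uu|^2d\nu_p=2-\tfrac2{\sqrt3}\tr(T^{1/2}P)\le2\eta+3x\le41\eta.$$
The left side is $\beta(p,m)^2$, where $m$ takes $p$ to $F(p)$ with derivative $U$. \eproof

\subsection{Behavior near infinity}
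In this subsection constants may depend on $M$ and $f$. The area of $\del M_r$ is comparable to $t^{-2}$, so we need errors that are $o(t^2)$.

\begin{lemma}\label{infinity}
Uniformly for $x\in\del M_r$, as $t=e^{-r}\to0$, we have
$$\beta(x,k_x)=o(t),\qquad d(F(x),D(x))=o(t^2),\qquad|dF(x)|=O(1).$$
\end{lemma}

{\bf Proof:} Let $x=\Ep_r(z)$ with $z$ in a compact subset of $\Omega$ that covers $X$. Conjugate $k_z^{-1}f$ by an element of a compact subset of $G$ so that $z=0$ and $x=(0,t)$ in upper half space. Call the resulting map $g$. On a disk $|w|\le\epsilon$ of uniform size we have
$$g(w)=w+cw^3+O(w^4),\qquad|g(w)-w|\le|w|/2,$$
with uniform constants. The measure $\nu_x$ has density $t^2/(\pi(t^2+|w|^2)^2)$, and $u_x(w)=U(w/t)$, where
$$U(w)=\frac{(2w,\,|w|^2-1)}{1+|w|^2}\in\CC\times\mathbb R.$$
The first and second derivatives of $U$ are $O((1+|w|)^{-2})$ and $O((1+|w|)^{-3})$. Put $e(w)=U(g(w)/t)-U(w/t)$. We claim that
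\begin{equation}\label{moments}
\int|e|^2d\nu_x=o(t^2)\qquad\mbox{and}\qquad\int e\,d\nu_x=o(t^2).
\end{equation}

On $|w|>\epsilon$ the measure $\nu_x$ is at most $Ct^2$ times spherical area. Let $m(\delta)$ bound the spherical area of $\{|g|<\delta\}$. The push-forward of area by $f$ has no atoms, so we can take $m(\delta)\to0$ as $\delta\to0$, uniformly in $z$. If $|w|>\epsilon>\delta$ and $|g(w)|\ge\delta$, then $|e|\le Ct/\delta$. So the integral of $|e|$ over $|w|>\epsilon$ is at most $Ct^2(t/\delta+m(\delta))$ for every $\delta$, which is $o(t^2)$.

On $|w|\le\epsilon$ we have $|e|\le Ct|w|$, so the integral of $|e|^2$ is $O(t^4|\log t|)$. More precisely,
$$e(w)=dU_{w/t}(cw^3/t)+O(t|w|^2),$$
and the error has integral $O(t^3|\log t|)$. On a circle $|w|=\mbox{const}$ the horizontal component of the main term has Fourier modes $3$ and $-1$, and the vertical component has modes $\pm2$. So the main term has integral zero. This proves \eqref{moments}.

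The first estimate in \eqref{moments} is the bound on $\beta$. It also shows that $g_*\nu_x$, viewed from $x$, converges weakly to the round measure. So the averaged Busemann function of $g_*\nu_x$ has Hessian bounded below on the unit ball about $x$. By the second estimate its gradient at $x$ is $o(t^2)$. Its minimum $k_x^{-1}F(x)$ is therefore within $o(t^2)$ of $x$. Finally $I-T$ is bounded below, so $dF$ is bounded by \eqref{dF}. \eproof

\begin{lemma}\label{hF}
$\displaystyle h(\rho,\Sigma)=\int_M(1-\Jac F)$, and so $\displaystyle\int_M\beta^2\le41\,h(\rho,\Sigma)$.
\end{lemma}

{\bf Proof:} By Stokes' theorem $\int_{M_r}(\Jac F-\Jac D)$ is, up to sign, the volume swept out by the geodesic homotopy from $D$ to $F$ on $\del M_r$. Both maps have bounded derivative there, the tracks have length $o(t^2)$, and $\del M_r$ has area $O(t^{-2})$. So this volume tends to zero. Now use \eqref{deficit} and Lemma \ref{jacobian}. \eproof

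\subsection{Recovering the Schwarzian}
In this subsection $C$ denotes a universal constant, while $o(\cdot)$ and $O(\cdot)$ may depend on $M$ and $f$. Fix a $G$-equivariant family of norms $|\cdot|_p$ on $\g$. If $d(p,q)\le2$ then $|\cdot|_p\le C|\cdot|_q$ and $\beta(p,m)\le C\beta(q,m)$.

\begin{lemma}\label{two}
There is a universal $\epsilon_0>0$ such that if $b=\beta(p,m)+\beta(p,m')\le\epsilon_0$, then $m^{-1}m'=\exp Y$ with $|Y|_p\le Cb$.
\end{lemma}

{\bf Proof:} Use the round metric seen from $p$, and fix three disjoint closed disks of definite size and separation. By Chebyshev's inequality each contains a point $\xi_j$ such that $m^{-1}f(\xi_j)$ and $m'^{-1}f(\xi_j)$ are both within $Cb$ of $\xi_j$. So $m^{-1}m'$ moves three well separated points by at most $Cb$. \eproof

If $\beta(p)=0$ for some $p$, the lemma shows that a minimizing sequence converges, and $f$ is the restriction of a single M\"obius transformation.

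\begin{lemma}\label{schwarzian}
$\displaystyle\|Sf\|_1\le C\int_M\beta^2$.
\end{lemma}

{\bf Proof:} By the remark above we may assume $\beta>0$. Choose $m_p\in G$, measurably in $p$, with
$$\beta(p,m_p)\le2\beta(p),\qquad m_{\gamma p}=\rho(\gamma)m_p\gamma^{-1}.$$
To do this, choose from a countable dense subset of $G$ on a fundamental domain. For $d(p,q)\le2$ let $c(p,q)=\log(m_p^{-1}m_q)$ if $m_p^{-1}m_q$ is the exponential of an element of $|\cdot|_p$-norm less than a small universal constant. Otherwise let $c(p,q)=0$.

Let $\phi_p(x)\ge0$ be a smooth function of $d(p,x)$, supported where $d(p,x)<1$, with $\int\phi_p(x)\,dp=1$. Define a $\Gamma$-equivariant $\g$-valued 1-form on $\Hs$ by
$$a=\iint c(p,q)\,\phi_p\,d\phi_q\;dp\,dq.$$
Since $\int d\phi_p\,dp=0$, we have
$$da=\iiint\big(c(p_0,p_1)+c(p_1,p_2)-c(p_0,p_2)\big)\,\phi_{p_0}\,d\phi_{p_1}\wedge d\phi_{p_2}\;dp_0\,dp_1\,dp_2.$$
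The expression in parentheses has norm at most $C\sum\beta(p_j)^2$. If all the $\beta(p_j)$ are small, this follows from Lemma \ref{two} and the Baker--Campbell--Hausdorff formula. Otherwise it holds because $c$ is bounded. So $|da|_x\le C\int_{B(x,1)}\beta^2$, where the ball is taken in $\Hs$. The relation $d(x,p)<1$ is symmetric and $\Gamma$-invariant, so Fubini's theorem gives
\begin{equation}\label{da}
\int_M|da|\le C\int_M\beta^2.
\end{equation}

Next we find the boundary value of $a$. Let $x\in\del M_r$ and $q\in B(x,1)$. By Lemma \ref{infinity},
$$\beta(x,m_q)\le C\beta(q)\le C\beta(x,k_x)=o(t).$$
Lemma \ref{two} then gives $m_q=k_x\exp\eta_q(x)$ with $|\eta_q(x)|_x=o(t)$. Hence $c(p,q)=\eta_q-\eta_p+o(t^2)$ for $p,q\in B(x,1)$. As $|a_0|_x=O(t^2)$, differentiating $\exp\eta_q=k^{-1}m_q$ gives $d\eta_q=-a_0+o(t^2)$. So the equivariant section $\eta=\int\eta_q\phi_q\,dq$ satisfies
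\begin{equation}\label{bdry}
a=\int\eta_q\,d\phi_q\,dq+o(t^2)=d\eta+a_0+o(t^2).
\end{equation}

Finally let $\mu$ be a smooth Beltrami differential on $X$ with $\|\mu\|_\infty\le1$, lifted to $\chat$. Let $v$ be a continuous vector field on $\chat$ with $\bar\del v=\mu$. It is smooth on $\Omega$ and unique up to adding an element of $\g$, so $v-\gamma_*v\in\g$. As in the visual extension of Ahlfors, Thurston and Reimann (see \cite[Appendix B]{McM}), let $\sigma(p)$ be the $L^2$-orthogonal projection of $v$ to $\g$ for the round metric seen from $p$. Then
$$\sigma(\gamma p)=\gamma_*\sigma(p)+(v-\gamma_*v),$$
so $\omega=d\sigma$ is equivariant and closed. Adding an element of $\g$ to $v$ does not change $\omega$. For a given $p$, the Cauchy transform lets us choose $v$ to be bounded by $C$ in the round metric seen from $p$. Therefore $|\omega|_p\le C$.

By Stokes' theorem, \eqref{bdry} and Lemma \ref{pairing},
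$$\int_{M_r}\kappa(da\wedge\omega)=\int_{\del M_r}\kappa(a_0\wedge\omega)+o(1)=-2i\int_XSf\,\mu+o(1).$$
Let $r\to\infty$, apply \eqref{da}, and take the supremum over $\mu$. \eproof

\subsection{Proof of Theorem \ref{main}}
The inequality follows from Lemmas \ref{hF} and \ref{schwarzian}. If $h=0$ then $\beta$ vanishes almost everywhere, so $f$ is the restriction of some $m\in G$. Then $\Sigma=\Sigma_X$, and equivariance gives $\rho(\gamma)=m\gamma m^{-1}$. \eproof

\section{Moving the conformal boundary}
In this section we prove Theorem \ref{uniformize}. Recall that $\hol$ is a local biholomorphism (see \cite{Dsurvey}) and that $X\mapsto\Sigma_X$ is holomorphic. So
$$\Theta=\int_X(\Phi_X-\Phi_\Sigma)\,d\pi$$
is a holomorphic 1-form on $P(S)$. Put $n(\Sigma)=\|\Phi_\Sigma-\Phi_X\|_1$. The $L^1$-norm is dual to the Teichm\"uller norm, so $|\Theta(\xi)|\le n(\Sigma)\|d\pi(\xi)\|$.

\subsection{A pluriharmonic function}
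A point of $E$ may have many extensions in $R$, or none, and $E$ may be singular. We deal with this first.

Let $\tilde E\to E$ be a resolution of singularities that is an isomorphism over the smooth locus. Let $\tilde P$ be the fiber product of $P_E$ and $\tilde E$ over $E$. This is a complex manifold, locally biholomorphic to $\tilde E$, and $\tilde P\to P_E$ is proper and onto. We pull back $\pi$, $\Theta$ and $n$ to $\tilde P$.

By generic smoothness and Verdier's generic triviality theorem \cite[Corollary 5.1]{Ver}, there are smooth, dense, Zariski open sets $R^\circ\subset R$ and $E^\circ\subset E$ such that restriction to $S$ is a surjective submersion $\res\colon R^\circ\to E^\circ$ and a locally trivial topological fibration. The set $P^\circ=\hol^{-1}(E^\circ)$ is the complement of a nowhere dense analytic subset of $\tilde P$.

\begin{lemma}\label{potential}
There is a pluriharmonic function $\hat h\ge0$ on $\tilde P$ with $d\hat h=\Re\Theta$ and $n\le C_0\hat h$, such that $\hat h(\Sigma)\le h(\rho,\Sigma)$ whenever $\rho\in R^\circ$ is an extension of $\Sigma$. The map $(\pi,\hat h)\colon\tilde P\to\T(S)\times\mathbb R$ is proper.
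\end{lemma}

{\bf Proof:} Over a small ball in $P^\circ$, the manifold of pairs $(\rho,\Sigma)$ with $\rho\in R^\circ$ has finitely many components, and each has connected fibers. By Theorem \ref{derivative}, on each component $h$ descends to a function on the ball with differential $\Re\Theta$. These functions differ by constants. Their minimum defines $\hat h$ on $P^\circ$, and $d\hat h=\Re\Theta$.

By density $\Re\Theta$ is closed on all of $\tilde P$. The intersection of $P^\circ$ with any small ball in $\tilde P$ is connected, so $\hat h$ agrees there with a local primitive of $\Re\Theta$. Thus $\hat h$ extends to $\tilde P$, and it is pluriharmonic because $\Theta$ is holomorphic. The bound $n\le C_0\hat h$ holds on $P^\circ$ by Theorem \ref{main}, and everywhere by continuity. Properness follows, since $(\pi,n)$ is proper on $P(S)$ and $P_E$ is closed. \eproof

\subsection{Fibers and paths}
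{\bf Proof that the fibers are discrete:} The form $\Theta$ vanishes along the fibers of $\pi$. So $\hat h$ is constant on each irreducible component of a fiber of $\tilde P\to\T(S)$, and by properness each such component is compact. The projective structures on $X$ form an affine space, so the image of the component in $P_E$ is a point. Thus each fiber of $P_E\to\T(S)$ is a countable analytic set, and is discrete. \eproof

From now on $R$ is full.

\medskip
{\bf Proof of (1):} The analytic space $P_E$ has pure dimension $\dim\T(S)$ and $\pi$ has discrete fibers. So $\pi$ is locally a finite branched covering. It follows that the critical set of $\pi$ on $\tilde P$ is a nowhere dense analytic set. Its image $Z$ has real Hausdorff codimension at least two.

Let $\alpha\colon[0,1]\to\T(S)$ be a $C^1$ path and let $\sigma_0\in\tilde P$ lie over $\alpha(0)$. View $\T(S)$ as a domain in a vector space. Almost every small translate of $\alpha$ misses $Z$, and the image of every neighborhood of $\sigma_0$ has interior. So there are translates $\alpha_j\to\alpha$ missing $Z$, and points $\sigma_j\to\sigma_0$ with $\pi(\sigma_j)=\alpha_j(0)$.

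The path $\alpha_j$ can be lifted from $\sigma_j$ for a short time. Along the lift, Lemma \ref{potential} gives
$$\Big|\frac{d\hat h}{ds}\Big|\le C_0\,\hat h\,\|\alpha_j'\|.$$
So $\hat h$ is bounded independently of $j$. By properness the lifts stay in a fixed compact set, and therefore exist on all of $[0,1]$.

Their images in $P_E$ are equicontinuous. Otherwise there would be subarcs of definite diameter whose projections shrink to a point, and a Hausdorff limit of these would be a non-trivial continuum in a fiber of $\pi$. By the Arzel\`a--Ascoli theorem a subsequence converges to a lift of $\alpha$ that starts at the image of $\sigma_0$. \eproof

The statements just proved do not need $N$ to be hyperbolizable. By Myers \cite{My}, any compact, connected, oriented $N$ with boundary $S$ contains a null-homotopic knot with hyperbolizable complement. A long surgery on this knot gives a hyperbolizable $N'$ with a surjection $\pi_1(N')\to\pi_1(N)$ compatible with $S$ (compare \cite{BW}). We may then regard $R$ as a subvariety of $\Hom(\pi_1(N'),G)$.

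\subsection{The constant 2}
If $\hat h$ were a function on $\T(S)$, the bound would be Harnack's inequality on a Teichm\"uller disk. To allow for branching we adapt Ahlfors' proof of the Schwarz lemma \cite{Ahl}.

\medskip
{\bf Proof of (2):} It suffices to show $n\le2\hat h$ on $\tilde P$. This gives (2) for $\rho\in R^\circ$. The general case follows because $R^\circ$ is dense in $R$, $\hol$ is a local homeomorphism and $h$ is continuous.

By continuity we need only consider a point $\sigma_0\in\tilde P$ where $\pi$ is a local biholomorphism and $n>0$. Let $X=\pi(\sigma_0)$ and $\Psi=\Phi_X-\Phi_\Sigma$. Put $\mu=\bar\Psi/|\Psi|$, with $\mu=0$ on any component of $X$ where $\Psi\equiv0$. Let $\iota\colon\mathbb D\to\T(S)$ be the holomorphic disk $\tau\mapsto X^{\tau\mu}$. It satisfies $\|\iota'(\tau)\|\le1/(1-|\tau|^2)$.

Let $\mathcal C$ be the normalization of the irreducible curve through $(0,\sigma_0)$ in
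$$\{(\tau,\sigma)\in\mathbb D\times\tilde P:\iota(\tau)=\pi(\sigma)\}.$$
On the Riemann surface $\mathcal C$ the function $\tau$ is holomorphic and non-constant. The function $\hat h$ is harmonic, and positive by the minimum principle. The map $(\tau,\hat h)$ is proper. We have $d\hat h=\Re(\varphi\,d\tau)$, where $\varphi$ is the holomorphic function obtained by pairing $\Phi_X-\Phi_\Sigma$ with $\iota'(\tau)$. It satisfies
$$\varphi(\sigma_0)=n(\sigma_0),\qquad|\varphi|\le\frac{C_0\hat h}{1-|\tau|^2}.$$

Fix $s<1$ and $\epsilon>0$. On the part of $\mathcal C$ where $|\tau|\le s$ put
$$u=e^{-\epsilon\hat h}\,\frac{|\varphi|}{\hat h}\,\frac{s^2-|\tau|^2}{2s}.$$
This vanishes where $|\tau|=s$ and is bounded by a multiple of $e^{-\epsilon\hat h}$. By properness it attains its maximum at a point $c$ with $|\tau(c)|<s$. Wherever $\tau$ is a local coordinate and $\varphi\ne0$,
$$\Delta_\tau\log u=\frac{|\varphi|^2}{\hat h^2}-\frac{4s^2}{(s^2-|\tau|^2)^2}.$$
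If $u(c)>1$, the right side is positive in a punctured neighborhood of $c$. Then $\log u$ is smooth, subharmonic and non-constant near $c$, contradicting the maximum principle. So $u\le1$. Evaluating at $\sigma_0$ and letting $\epsilon\to0$ and $s\to1$ gives $n(\sigma_0)\le2\hat h(\sigma_0)$. \eproof

\section{Degree one maps and drilling}
{\bf Proof of Theorem \ref{maps}:} For (1), let $\rho$ be the composition of $\psi_*$ with the holonomy of $M'$, and let $\Sigma$ be the pull-back of the projective boundary of $M'$. A holomorphic covering is a local isometry of hyperbolic metrics. So we may homotope $\psi$, relative to $X$, until it takes each Epstein surface $\del M_r$ with $r$ large to $\del M'_r$, compatibly with the covering. A lift of this map serves as $D$. Each term in the definition of $V_R(\rho,\Sigma)$ is then $d$ times the corresponding term for $M'$, so $V_R(\rho,\Sigma)=d\,V_R(M')$.

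The inequality now follows from Theorem \ref{main}. If the right side vanishes, then $\psi_*$ is conjugate to an inclusion of Kleinian groups, and $\psi$ is homotopic to the corresponding covering.

For (2), use $\psi$ to identify the two Teichm\"uller spaces. The function
$$h(X)=V_R(M_X)-V_R(M'_X)$$
is non-negative by (1). By Theorem \ref{derivative} it is pluriharmonic, and its differential has Teichm\"uller norm $\|\Phi_{M_X}-\Phi_{M'_X}\|_1$. On each disk $\tau\mapsto X^{\tau\mu}$ with $\|\mu\|_\infty=1$, Harnack's inequality gives $|\nabla h(0)|\le2h(0)$. This proves (2).

For (3), note first that the proof of (2) also works when the source is a convex cocompact orbifold with conformal boundary a closed surface. Indeed, by Selberg's lemma we can apply Theorems \ref{derivative} and \ref{main} in a finite manifold cover, where every quantity is multiplied by the degree of the cover.

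We now use the hyperbolic Dehn filling theorem for geometrically finite manifolds \cite[Theorem 7.2]{Br}: the structures near $\hat M$ are parameterized by the conformal boundary and the Dehn filling coordinates. So for large $j$ there is a convex cocompact orbifold $M_j$ with underlying space $M$, cone angle $2\pi/j$ along $K$, and conformal boundary $X$. Forgetting the orbifold structure gives a degree one map $M_j\to M$. Hence
$$\|\Phi_{M_j}-\Phi_M\|_1\le2\big(V_R(M_j)-V_R(M)\big).$$

As $j\to\infty$ the projective boundaries converge to that of $\hat M$. The metrics converge smoothly on the region bounded by a fixed Epstein surface and any fixed horospherical tori, and the cusps are replaced by tubes whose boundaries approximate these tori. The volume of a tube is at most half the area of its boundary, which is small if the tori are deep in the cusps. So $\Phi_{M_j}\to\Phi_{\hat M}$ and $V_R(M_j)\to V_R(\hat M)$, and (3) follows. \eproof

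\end{document}
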